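\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\fb}{\mathfrak{b}}

\title{\bf Weyl's law for the Hodge Laplacian on compact complex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
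\noindent Let $(X,h)$ be a compact Hermitian complex space of pure dimension $n$, with arbitrary singularities. We prove that $d_{\max}=d_{\min}$ on the regular part of $X$ in every degree, that the Hodge Laplacian on $k$-forms has discrete spectrum for every $k$, and that its eigenvalues obey Weyl's law with the optimal remainder $O(\lambda^{n-1/2})$. As a step of the proof we identify the $L^2$-cohomology with intersection cohomology. We then obtain the same spectral results for the Friedrichs extension of the Hodge-Kodaira Laplacian in every bidegree.
\end{abstract}

\tableofcontents

\section*{Introduction}

The regular part of a singular projective variety, or of a singular compact Hermitian complex space, is an incomplete Riemannian manifold. Its curvature is usually unbounded, and in general no normal form for the metric is available near the singular set. Even integration by parts and the discreteness of the spectrum are therefore delicate; see for instance \cite{CGM}, \cite{BL1}, \cite{LT}, \cite{PS}, \cite{GL}, \cite{OR}. For functions these questions were settled by Li and Tian \cite{LT} on projective varieties and by Bei \cite{Bei} on compact irreducible Hermitian complex spaces $(X,h)$ of dimension $n>1$. Bei proves that $W^{1,2}_0=W^{1,2}$ on $\reg(X)$, that the Friedrichs extension $\Delta^{\cF}$ of the Laplace-Beltrami operator has discrete spectrum $\{\lambda_j\}$, and that
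\begin{equation}\label{old}
\liminf_{j\to\infty}\lambda_jj^{-1/n}>0,\qquad \Tr(e^{-t\Delta^{\cF}})\le Ct^{-n}\quad(0<t\le1).
\end{equation}
Our goal is to replace these inequalities by Weyl's law with the best possible remainder, and functions by forms of every degree. Complex spaces will be reduced and of pure dimension, and nothing is assumed about their singularities.

The first section collects background material. The second contains the main results and begins with the $L^2$-Stokes theorem.

\begin{teo}\label{A}
Let $(X,h)$ be a compact Hermitian complex space of dimension $n\ge1$. For every $k$:
\begin{enumerate}
\item $d_{k,\max}=d_{k,\min}$ on $L^2\Omega^k(\reg(X),h)$.
\item The $k$-th $L^2$-cohomology group of $(\reg(X),h)$ is isomorphic to the middle perversity intersection cohomology group $IH^k(X,\C)$.
\end{enumerate}
\end{teo}

By the first point the absolute and relative extensions of the Hodge Laplacian on $k$-forms coincide. We denote this operator by $\Delta_k$, so that $\Delta_0=\Delta^{\cF}$. Let $N(P,\lambda)$ be the number of eigenvalues $\le\lambda$ of an operator $P$, with multiplicity. Our main theorem is the following.

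\begin{teo}\label{B}
In the setting of Th.~\ref{A}, the operator $\Delta_k$ has discrete spectrum for every $k=0,\dots,2n$, and
\begin{align}
N(\Delta_k,\lambda)&=\binom{2n}{k}\frac{\vol_h(\reg(X))}{(4\pi)^n\,n!}\,\lambda^n+O(\lambda^{n-\frac12})&&(\lambda\to\infty),\label{weyl}\\
\Tr(e^{-t\Delta_k})&=\binom{2n}{k}\frac{\vol_h(\reg(X))}{(4\pi t)^n}+O(t^{\frac12-n})&&(t\to0).\label{heat}
\end{align}
The same holds for the Friedrichs extension of the Hodge Laplacian on $k$-forms.
\end{teo}

The remainder in \eqref{weyl} cannot be replaced by $o(\lambda^{n-1/2})$: on $\C\mathbb P^n$ an eigenvalue $\lambda$ of $\Delta_0$ has multiplicity of order $\lambda^{n-1/2}$.

Let us compare these statements with earlier work. For curves the heat trace has a full expansion \cite{BL2}. Upper bounds for the eigenvalues of $\Delta_0$ on varieties are given in \cite{Kok}, and Weyl laws for singular manifolds with controlled curvature blow-up in \cite{CPR}. On forms, for projective varieties with isolated singularities, Grieser and Lesch \cite{GL} used estimates of Pardon and Stern \cite{PS} to prove $d_{k,\max}=d_{k,\min}$ for $k\ne n-1,n$ and discreteness for $k\ne n,n\pm1$. They conjectured the first point of Th.~\ref{A} for all projective varieties. The second point is the conjecture of Cheeger, Goresky and MacPherson \cite{CGM}. The case of isolated singularities is due to Ohsawa \cite{Oh1}. The general case is asserted in \cite{Oh2}, but later authors credit only the isolated case \cite{PS} or list the general one as open \cite{Ru}. We do not use the results of \cite{Oh1,Oh2}. The second point of Th.~\ref{A} enters the proof of Th.~\ref{B}, where it controls the middle degree.

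The third section deals with the Hodge-Kodaira Laplacian. The metric need not be K\"ahler.

\begin{teo}\label{Cc}
In the setting of Th.~\ref{A}, let $P$ be the Friedrichs extension of $\Delta_{\db,p,q}$ in any bidegree, or its absolute extension if $p=n$, or its relative extension if $p=0$. Then $P$ has discrete spectrum and
\begin{equation}\label{weyl2}
N(P,\lambda)=\binom np\binom nq\frac{\vol_h(\reg(X))}{(2\pi)^n\,n!}\,\lambda^n+O(\lambda^{n-\frac12}).
\end{equation}
\end{teo}

For arbitrary singularities, discreteness and bounds of type \eqref{old} were known in bidegrees $(0,0)$ and $(n,0)$, in their duals, and in several further bidegrees when $n=2$ \cite{Bei,Bei2}. For isolated singularities see \cite{GL,OR,Bei2}. We make no claim about the remaining absolute and relative extensions.

The main new ingredient is a weighted Hardy inequality which remains valid in the critical degree $n-1$ (Prop.~\ref{hardy}). It belongs to the family of estimates of Donnelly and Fefferman \cite{DF} used in \cite{Oh1,PS}. Its proof splits Witten's deformed differential \cite{Wi} as in the theory of Higgs bundles, and was suggested by the $\C^*$-action in that theory \cite{Si}. Lipschitz stratifications \cite{Mo,Pa}, in the uniform version of Halupczok and Yin \cite{HY}, reduce each problem to a finite set of points. The passage to the sharp remainder follows the rescaling method of Seeley \cite{Se} and Ivrii \cite{Iv}.

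\section{Background material}

A Hermitian metric on a complex space $X$ is a Hermitian metric $h$ on $\reg(X)$ which, near each point of $X$, is induced by a smooth Hermitian metric through a local embedding in some $\C^N$. Let $\B\subset\C^N$ be the open unit ball. A \emph{chart} identifies an open subset of $X$ with the part in $\B$ of an analytic set defined near $\overline\B$, the ambient metric being defined near $\overline\B$ as well. Balls $B(x,r)$ are Euclidean. The letters $c,C$ denote positive constants which may change from line to line.

A form on an open set $U\subset X$ means a complex valued form on $\reg(U)$. Differential operators act on $\reg(U)$ in the sense of distributions, and $P^t$ is the formal adjoint of $P$. \emph{Supports are taken in $U$}, so a compact support may meet $\sing(X)$. As usual $P_{\min}$ is the closure of $P$ on the space $\Omega_c(\reg(U))$ of smooth forms with compact support in $\reg(U)$, and $P_{\max}=(P^t_{\min})^*$.

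Let $\cL^k(U)$ be the space of $k$-forms $u$ such that $u$ and $du$ are square integrable near every point of $U$, and let $\cL^k_c(U)$ be the subspace of forms with compact support. Then $\cL^\bullet$ is a complex of fine sheaves, independent of $h$. We say that \emph{Stokes' formula holds on $U$} if
$$\fb(u,y):=\int_{\reg(U)}\big(du\wedge y+(-1)^ku\wedge dy\big)=0$$
whenever $u\in\cL^k(U)$, $y\in\cL^{2n-1-k}(U)$ and $\supp u\cap\supp y$ is compact. This property is local. By taking adjoints, it is equivalent to $\cL_c(U)\subset\cD(d_{\min})$. If it holds and $U$ has a proper function with bounded differential, the usual cutoff argument gives $d_{\max}=d_{\min}$. On any Riemannian manifold $(M,g)$ with $d_{\max}=d_{\min}$, the operator $D=d+d^t$ is self-adjoint on
$$\cW(M,g):=\{u:\ u,\ du,\ d^tu\in L^2\},\qquad\text{and}\quad\|Du\|^2=\|du\|^2+\|d^tu\|^2 .$$

Pull-back by a bi-Lipschitz homeomorphism of Riemannian manifolds is bounded on $L^2$ forms and commutes with $d_{\max}$ \cite{GKS}. Hence $\cL^\bullet$ and Stokes' formula are invariant under bi-Lipschitz homeomorphisms preserving the regular parts. If Stokes' formula holds on $Y$, it holds on $\C\times Y$. Indeed, expand a form in $\cL_c(\C\times Y)$ in a Fourier series on a large square of $\C$: the coefficients lie in $\cL_c(Y)$ and the series converges in the graph norm.

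We also use the homotopy formula on a product $I\times M$, with $I$ an interval (compare \cite{Ch}). Fix a bounded subinterval $J$. Let $Au$ be the average of $u|_{\{s_0\}\times M}$, and $Ku$ the average of $\int_{s_0}^s\iota_{\partial_s}u$, over $s_0\in J$. Then
\begin{equation}\label{homotopy}
u=dKu+Kdu+\pr^*Au,\qquad dAu=Adu
\end{equation}
if $u$ and $du$ are locally square integrable, up to the ends of $J$. When $J=I$ we have $\|Ku\|\le|I|\,\|u\|$ and $\|\pr^*Au\|\le\|u\|$.

\medskip
We turn to subanalytic geometry, for which we refer to \cite{DM}. Call a collection of analytic subsets of $\B$ of pure dimension $n$ \emph{tame} if its members are among the fibres of one globally subanalytic subset of some $\C^N\times\R^l$. A chart gives a tame collection with one member. The rescalings $r^{-1}(Y\cap B(x,r)-x)$, $B(x,r)\subset\B$, of the members $Y$ of a tame collection form a tame collection. So do those of their sections by affine complex hyperplanes which have pure dimension $n-1$. We need four known results.
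\begin{itemize}
\item[(F1)] A tame collection contains finitely many homeomorphism types (Hardt's theorem).
\item[(F2)] If $M$ is a bounded subanalytic $C^1$ submanifold, the angle between $x$ and $T_xM$ tends to zero as $x\to0$ in $M\setminus\{0\}$ (Whitney's lemma, a consequence of curve selection).
\item[(F3)] A complex analytic set which near a point is bi-Lipschitz homeomorphic to a ball, for the Euclidean distance, is smooth at that point \cite{Sa}.
\item[(F4)] The closures of the members $Y$ of a tame collection admit subanalytic $C^1$ stratifications $\emptyset\ne Y^0\subset\dots\subset Y^{2n}=\overline Y$, with $\#Y^0\le C$, which satisfy Mostowski's conditions with one constant $C$ \cite[Section 1.3]{HY}.
\end{itemize}
Here the $Y^i$ are closed and $Y^i\setminus Y^{i-1}$ is empty or a manifold of real dimension $i$. We use the following part of the conditions in (F4), in the third of the equivalent forms given in \cite{HY}. Let $\Pi_a$ be the orthogonal projection onto the tangent space at $a$ of the stratum through $a$. Given $a\in Y^i\setminus Y^{i-1}$ with $i\ge1$, put $a_0=a$ and $e_0=i$. Let $a_{l+1}$ be a point of $Y^{e_l-1}$ nearest to $a$, and $e_{l+1}$ the dimension of its stratum; stop when $e_m=0$. Then, for $0\le l<m$ and $b\in Y^i$ with $|a-b|<|a-a_1|$,
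\begin{equation}\label{most}
\|(1-\Pi_a)\Pi_{a_1}\cdots\Pi_{a_l}\|\le C\frac{|a-a_1|}{|a-a_{l+1}|},\qquad
\|(\Pi_a-\Pi_b)\Pi_{a_1}\cdots\Pi_{a_l}\|\le C\frac{|a-b|}{|a-a_{l+1}|}.
\end{equation}

\begin{prop}\label{structure}
For a tame collection of dimension $n\ge1$ there is a constant $C$ such that each member $Y$ has a set $S\subset\overline Y$ of at most $C$ points with the following properties.
\begin{enumerate}
\item Let $x\in Y\setminus S$ and $0<r\le C^{-1}\min(\dist(x,S),1-|x|)$. There are a complex hyperplane $H\ni x$, for which $Y'=Y\cap H\cap B(x,r)$ has pure dimension $n-1$, and a $2$-bi-Lipschitz homeomorphism $\Phi$ of $(-r,r)^2\times Y'$ onto an open set between $Y\cap B(x,r/2)$ and $Y\cap B(x,3r)$. It preserves regular parts and $\Phi(0,x)=x$.
\item Let $p\in S\cap Y$, let $r$ be small and put $L=Y\cap\partial B(p,r)$. Then $L^\circ=L\cap\reg(Y)$ is a manifold, and there is a homeomorphism $\Psi:(0,\infty)\times L\to Y\cap B(p,r)\setminus\{p\}$ which maps $(0,\infty)\times L^\circ$ onto the regular part. The local Lipschitz constants of $\Psi$ at $(s,y)$ and of $\Psi^{-1}$ at $\Psi(s,y)$ are at most $C'e^{C's}$, and $re^{-C's}\le|\Psi(s,y)-p|\le re^{-s/C'}$, for some $C'$.
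\end{enumerate}
\end{prop}

\begin{proof}
Take $S=Y^0$. We first recall the extension of vector fields from \cite{Mo,Pa}, in order to see that its constants are uniform. Let $V$ be an $\ell$-Lipschitz field on $\C^N$, tangent to the strata of $Y^{i-1}$. For $a\in Y^i\setminus Y^{i-1}$ we have
$$V(a)=\sum_{l=0}^{m-1}\Pi_{a_1}\cdots\Pi_{a_l}\big(V(a_l)-V(a_{l+1})\big),\qquad|a_l-a_{l+1}|\le2|a-a_{l+1}|.$$
By \eqref{most}, $|(1-\Pi_a)V(a)|\le C\ell\dist(a,Y^{i-1})$, and $|(\Pi_a-\Pi_b)V(a)|\le C\ell|a-b|$ when $|a-b|<\dist(a,Y^{i-1})$. Hence $a\mapsto\Pi_aV(a)$ is $C\ell$-Lipschitz on $Y^i$. Extend it to $\C^N$ by Kirszbraun's theorem and repeat with $i+1,\dots,2n$.

Let $x\in Y\setminus S$ and $d_j=\dist(x,Y^j)$. Fix a small $\varepsilon>0$ and let $j$ be the first index with $d_j\le\varepsilon d_{j-1}$, so that $d_{j-1}\ge\varepsilon^{2n}d_0$. Let $y\in Y^j$ be nearest to $x$, and let $v$ be any unit vector tangent to the stratum at $y$. The field $(1-2|\cdot-y|/d_{j-1})_+v$ vanishes on $Y^{j-1}$. The above procedure turns it into a $C/d_{j-1}$-Lipschitz field $V$, tangent to all strata, with $V(y)=v$. For a suitable uniform $\varepsilon$ we obtain
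\begin{equation}\label{field}
|x-y|\le d_0/10,\qquad|V(x)-v|\le1/10,\qquad\operatorname{Lip}(V)\le C/d_0 .
\end{equation}

The local flow in $\B$ of any Lipschitz field tangent to $\reg(Y)$ preserves $Y$. Indeed, the trajectories meeting $\sing(Y)$ fill a set of Hausdorff dimension at most $2n-1$. All other trajectories starting in $Y$ stay in $\reg(Y)$, and they are dense in $Y$. By (F3) the flow also preserves $\reg(Y)$. This applies to $V$ and, since $\reg(Y)$ is complex, to $iV$.

For the \emph{first property} normalize $|V(x)|=1$ and let $H$ be the complex hyperplane through $x$ orthogonal to $V(x)$. Let $\Phi(s_1,s_2,z)$ be obtained from $z\in H\cap B(x,r)$ by following $iV$ for time $s_2$ and then $V$ for time $s_1$. This map differs from the isometry $z+(s_1+is_2)V(x)$ by a map with Lipschitz constant $O(r/d_0)$, which we may assume to be at most $1/2$. Moreover $\Phi(s,z)\in Y$ if and only if $z\in Y$. The first property follows, using (F3) for the regular parts.

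For the \emph{second property} translate $p$ to $0$. For $x$ near $0$ we have $d_0=|x|$, and by (F2) we can choose $v$ with $|v-y/|y||\le1/10$. Then \eqref{field} gives $\operatorname{Re}\langle V(z),z\rangle\ge|z|/2$ on $B(x,c|x|)$. Glue the fields $|x|V$ with a partition of unity of Whitney type. We get a Lipschitz field $\Xi$ tangent to $\reg(Y)$, with $\Xi(0)=0$ and $\operatorname{Re}\langle\Xi(z),z\rangle\ge c|z|^2$ on $Y$ near $0$. Let $\Psi$ be the flow of $-\Xi$ starting from $L$. The estimates follow from this uniform transversality and Gronwall's lemma.
\end{proof}

In the rest of this section we discuss K\"ahler identities. For a smooth real function $\varphi$ on a K\"ahler manifold, let $\alpha$ and $\overline\alpha$ be exterior multiplication by $\partial\varphi$ and $\db\varphi$. Put
$$\delta'=\partial+\overline\alpha,\qquad\delta''=\db+\alpha,\qquad d_\varphi=\delta'+\delta''=e^{-\varphi}\circ d\circ e^{\varphi},$$
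$$Q_\varphi(u)=\|d_\varphi u\|^2+\|d^t_\varphi u\|^2,\qquad E_\varphi(u)=\|\delta'u\|^2+\|\delta''u\|^2+\|\delta'^{\,t}u\|^2+\|\delta''^{\,t}u\|^2.$$
Let $\Lambda$ be the adjoint of multiplication by the K\"ahler form. The principle that $d_{\max}=d_{\min}$ yields K\"ahler identities goes back to \cite{BL1}, and approximation by complete metrics to \cite{De,Oh1}.

\begin{prop}\label{kahler}
Let $(M,g)$ be a K\"ahler manifold with $d_{\max}=d_{\min}$ which admits some complete K\"ahler metric $\hat g$. Let $d\varphi$ and $\partial\db\varphi$ be bounded and let $u\in\cW(M,g)$. Then the components $u^{p,q}$ lie in $\cW(M,g)$, $\|Du\|^2=\sum\|Du^{p,q}\|^2$, and
\begin{gather}
\|\partial u\|^2+\|\partial^tu\|^2=\|\db u\|^2+\|\db^tu\|^2,\label{K1}\\
Q_\varphi(u)=E_\varphi(u)+2\langle[i\partial\db\varphi,\Lambda]u,u\rangle.\label{K2}
\end{gather}
\end{prop}

\begin{proof}
For $u\in\Omega_c(M)$ only \eqref{K2} needs a proof. We use graded commutators. We have $[\Lambda,\partial]=i\db^t$ and $[\Lambda,\db]=-i\partial^t$; commuting the latter with $\varphi$ gives $[\Lambda,\overline\alpha]=i\alpha^*$. By the Jacobi identity
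$$[\Lambda,\partial\db\varphi]=[\Lambda,[\partial,\overline\alpha]]=i[\db^t,\overline\alpha]+i[\partial,\alpha^*].$$
Since $[\partial,\db^t]=[\overline\alpha,\alpha^*]=0$, this says that $[\delta',\delta''^{\,t}]=[i\partial\db\varphi,\Lambda]$. This operator is symmetric, and \eqref{K2} follows by expanding $[d_\varphi,d_\varphi^t]$.

Now let $u\in\cW(M,g)$, and put $g_j=g+\hat g/j$. Identify $L^2(g_j)$ with $L^2(g)$ by the pointwise positive isometries. These preserve bidegree and tend to the identity locally smoothly. Let $u_j=(D_j+i)^{-1}(D+i)u$. Then
$$\|u_j\|^2+\|du_j\|^2+\|d^t_ju_j\|^2=\|u\|^2+\|du\|^2+\|d^tu\|^2.$$
Any weak limit $w$ of $u_j$ lies in $\cW(M,g)$ and satisfies $(D+i)w=(D+i)u$, so $w=u$. The equality of norms shows that $(u_j,du_j,d_j^tu_j)\to(u,du,d^tu)$ strongly. As $g_j$ is complete, we may keep this convergence and take $u_j\in\Omega_c(M)$.

For $|z|=1$ write $z\cdot u=\sum z^pu^{p,q}$. From $\|D_j(z\cdot u_j)\|=\|D_ju_j\|$ we get $z\cdot u\in\cW(M,g)$ and $\|D(z\cdot u)\|\le\|Du\|$. Applying this to $z^{-1}$ and $z\cdot u$ gives equality. Hence $d(z\cdot u_j)$ and $d_j^t(z\cdot u_j)$ also converge strongly. Averaging over roots of unity, we see that the images of each $u_j^{p,q}$ under $\partial,\db,\partial^t_j,\db^t_j$ converge strongly. The operators of order zero in \eqref{K2} are uniformly bounded, because $g_j\ge g$, and converge pointwise. So all the identities pass to the limit.
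\end{proof}

We will apply such identities through the standard Hilbert space lemma behind $L^2$-estimates. Write $\|u\|_\varphi=\|e^{-\varphi}u\|$ and consider the complex $d_{\max}$ for this norm.
\begin{itemize}
\item[(H)] Suppose that $W\ge c>0$ and $\int W|u|^2\le Q_\varphi(u)$ for all $L^2$ $k$-forms. Then every closed $k$-form $y$ of the complex has a primitive of norm at most $c^{-1/2}\|y\|_\varphi$. Every $k$-form $v$ in the domain of $d$ and orthogonal to $\ker d$ satisfies $\|W^{1/2}v\|_\varphi\le\|dv\|_\varphi$.
\end{itemize}
Here and below, to say that a $0$-form has a primitive means that it vanishes.

\section{Main results}

We begin with local estimates. Let $U\subset\B$ be an analytic set of pure dimension $n\ge1$, and put $U^*=U\setminus\{0\}$. Give $U$ the metric $g$ with K\"ahler form
$$\omega=i\partial\db\psi,\qquad\psi=-\log(1-|x|^2).$$
On $\B$ one has $|\partial\psi|^2=|x|^2$, so $|\partial\psi|^2\le\min(1,\psi)$ on $\reg(U)$.

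\begin{lem}\label{ball}
Let $U'$ be $U$ or $U^*$, and let $\varphi$ be smooth on $\B$ or $\B\setminus\{0\}$ respectively. If Stokes' formula holds on $U'$, then the conclusions of Prop.~\ref{kahler} hold for every $u\in\cW(\reg(U'),g)$ with compact support in $U'$.
\end{lem}

\begin{proof}
The complement of an analytic subset of $\B$ has a complete K\"ahler metric \cite{Gr}, and hence so does $\reg(U')$. We may cut off $\varphi$ away from $\supp u$. If $U'=U$, the function $\psi$ is proper with bounded differential, so $d_{\max}=d_{\min}$. If $U'=U^*$, add to $\omega$ the form $-\varepsilon i\partial\db(\chi\log(-\log|x|^2))$, where $\chi$ is a cutoff equal to $1$ near $0$ and vanishing near $\supp u$. For small $\varepsilon$ we get a K\"ahler metric, equal to $g$ near $\supp u$, for which $\log(-\log|x|^2)$ has bounded differential near $0$. Prop.~\ref{kahler} applies to this metric.
\end{proof}

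In the next two propositions we assume that $0\in\sing(U)$ and that \emph{Stokes' formula holds on $U^*$}. Put
$$t=-\log\psi,\qquad\sigma=|\partial\psi|^2/\psi=\psi|\partial t|^2\in[0,1].$$
As $x\to0$ we have $t\to+\infty$, and $\sigma\to1$ by (F2). We write $f''_\pm=\max(\pm f'',0)$.

\begin{prop}\label{hardy}
There is a constant $\kappa=\kappa(n)\ge1$ with the following property. Let $m\ge4\kappa$, and let $f\in C^\infty(\R)$ satisfy $f(t)=-e^{-t}$ for $t\le0$, $0<f'\le m$ for $t\ge0$, $f'=m$ for large $t$, and
$$-f'\le f''\le\frac{f'^2}{4\kappa m}.$$
Put $\varphi=f(t)$ and $W=|\partial\varphi|^2/(2\kappa m)+f''_-/\psi$. Then every $L^2$ form $u$ of degree $k\le n-1$ satisfies
\begin{equation}\label{Hardy}
\int W|u|^2\le4\,Q_\varphi(u).
\end{equation}
\end{prop}

\begin{proof}
We may assume $Q_\varphi(u)<\infty$. Suppose first that $u$ has compact support in $U^*$, so that Lemma~\ref{ball} applies. We have
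$$i\partial\db\varphi=-\frac{f'}{\psi}\,\omega+(f'+f'')\,i\partial t\wedge\db t.$$
At each point choose a unitary coframe $e_1,\dots,e_n$ with $\partial t$ a multiple of $e_1$. On a monomial containing exactly $b\in\{0,1,2\}$ of the factors $e_1,\overline e_1$, the operator $\psi[i\partial\db\varphi,\Lambda]$ is multiplication by
$$(n-k)f'+\sigma(f'+f'')(b-1).$$
For $b\ge1$ this is at least $f'$. For $b=0$ it is at least $(1-\sigma)f'-\sigma f''\ge f''_--\sigma f''_+$. Write $u=u^0+u^+$, where $u^0$ collects the monomials with $b=0$, and set
$$G=E_\varphi(u)+\int\frac{f'}{\psi}|u^+|^2 .$$
Since $f'\ge f''_-$, formula \eqref{K2} gives
\begin{equation}\label{first}
Q_\varphi(u)\ge G+\int\frac{f''_-}{\psi}|u|^2-2\int f''_+|\partial t|^2|u|^2 .
\end{equation}

We claim that, for some $\kappa=\kappa(n)$ and all $m\ge1$,
\begin{equation}\label{second}
\int|\partial\varphi|^2|u|^2\le\kappa mG.
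\end{equation}
Put $F=(mG)^{1/2}$. We have $\sigma f'\le m$ everywhere, because $\sigma f'=|\partial\psi|^2$ for $t\le0$. Since $|\partial\varphi|^2=\sigma f'^2/\psi$, it follows that $\||\partial\varphi|u^+\|\le F$. As $\overline\alpha^*u^0=0$, we get
$$\|\partial^tu\|\le\|\delta'^{\,t}u\|+\|\overline\alpha^*u^+\|\le2F.$$
Let $u_p$ be the component of $u$ of bidegree $(p,k-p)$, and put $\nu_p=\||\partial\varphi|u_p\|$. The components of $\delta'u$ and $\delta''u$ are $\partial u_p+\overline\alpha u_{p+1}$ and $\db u_p+\alpha u_{p-1}$, so these have norm at most $F$. Using \eqref{K1} for $u_p$ in the second step, we obtain successively
$$\|\partial u_p\|\le\nu_{p+1}+F,\qquad\|\db u_p\|\le\nu_{p+1}+3F,\qquad\|\alpha u_{p-1}\|\le\nu_{p+1}+4F.$$
Now $|\alpha u^0_{p-1}|=|\partial\varphi||u^0_{p-1}|$ and $\||\partial\varphi|u^+_{p-1}\|\le F$. Hence $\nu_{p-1}\le\nu_{p+1}+6F$. Since $\nu_p=0$ for $p>k$, descending induction proves \eqref{second}.

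By the upper bound on $f''$, the last term in \eqref{first} is at most $(2\kappa m)^{-1}\int|\partial\varphi|^2|u|^2$ in absolute value. Thus \eqref{first} and \eqref{second} give
\begin{equation}\label{third}
\int W|u|^2\le Q_\varphi(u).
\end{equation}

It remains to remove the condition on the support. For a Lipschitz function $0\le\zeta\le1$ we have
$$Q_\varphi(\zeta u)^{1/2}\le Q_\varphi(u)^{1/2}+\||d\zeta|u\|.$$
Take $\zeta=\chi(t-j)\chi(\psi/j)$, where $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, and let $j\to\infty$. By Fatou's lemma \eqref{third} holds whenever $u$ and $|\partial t|u$ are in $L^2$. Since $|\partial t|^2\le e^t$, for an arbitrary $u\in L^2$ it therefore holds for $\zeta u$, with $\zeta=\min(1,e^{(R-t)/2})$. As $|dt|^2=2|\partial t|^2$, this gives
$$\int W|\zeta u|^2\le2Q_\varphi(u)+\int_{t>R}|\partial t|^2|\zeta u|^2<\infty .$$
For large $R$ we have $W=m|\partial t|^2/(2\kappa)\ge2|\partial t|^2$ on $\{t>R\}$. We absorb the last integral and let $R\to\infty$.
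\end{proof}

Call $v\in\cL(U)$ \emph{admissible} if $|\partial t|\,v/(t\log t)$ is square integrable near $0$. The cutoffs $\chi_j=\chi(\log\log t-j)$ vanish near $0$ and satisfy $|d\chi_j|\le C|\partial t|/(t\log t)$. So for admissible $v$ we have $\chi_jv\to v$ in the graph norm near $0$, and Stokes' formula on $U^*$ gives
\begin{equation}\label{adm}
\fb(v,y)=0\qquad\text{for all }y\in\cL_c(U).
\end{equation}
We say that $u$ has \emph{polynomial growth} if $|x|^lu$ is square integrable near $0$ for some $l$.

\begin{prop}\label{solve}
Let $u\in\cL^k(U^*)$, $k\le n-1$, vanish near $\partial\B$ and have polynomial growth, and let $du\in L^2$. There is an admissible $v\in\cL^k(U)$ such that $dv=du$ and $u-v$ is a weak limit, in $L^2$ on compact subsets of $U^*$, of forms in $d\cL^{k-1}(U^*)$. If $u\in L^2$, we can arrange that $u=v+dw$ with $w$ admissible.
\end{prop}

\begin{proof}
Choose a smooth $\beta:\R\to(0,1]$ equal to $1$ for $t\le0$ and to $1/t+2/(t\log t)$ for large $t$. Define $f_\infty$ by $f_\infty''=-\beta f_\infty'$ and $f_\infty=-e^{-t}$ for $t\le0$. For large $t$ we have $f'_\infty=c/(t\log^2t)$. So $f_\infty$ is bounded above, the function $W_\infty=-f''_\infty/\psi$ has a positive lower bound, and near $0$
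$$W_\infty\ge c\,|\partial t|^2/(t\log t)^2.$$

Fix $m\ge4\kappa$ with $\psi^mu\in L^2$. For large $T$ choose $f_T\ge f_\infty$ as in Prop.~\ref{hardy}, with $f_T=f_\infty$ on $(-\infty,T]$: after $T$, let $f_T'$ level off and then increase to $m$ sufficiently slowly. Put $\varphi_T=f_T(t)$. The corresponding function $W_T$ has a positive lower bound, because $\sigma\to1$, and $W_T\ge W_\infty$ on $\{t\le T\}$. Moreover $\|u\|_{\varphi_T}<\infty$, and $\|du\|_{\varphi_T}$ is bounded independently of $T$.

Let $v_T$ be the projection of $u$ onto $(\ker d)^\perp$ for the norm $\|\cdot\|_{\varphi_T}$. By \eqref{Hardy} and (H), in degrees $k$ and $k-1$, we have $u=v_T+dw_T$ with
$$\|W_T^{1/2}v_T\|_{\varphi_T}\le2\|du\|_{\varphi_T},\qquad\|W_T^{1/2}w_T\|_{\varphi_T}\le2\|u\|_{\varphi_T}.$$
Along a sequence $T\to\infty$ the forms $v_T$ converge weakly on compact subsets of $U^*$. The limit $v$ satisfies $dv=du$ and $\int W_\infty|v|^2e^{-2f_\infty(t)}<\infty$, so it is admissible. If $u\in L^2$, then $\|u\|_{\varphi_T}$ is bounded too, and the same argument applies to $w_T$.
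\end{proof}

We can now prove the first point of Th.~\ref{A}.

\begin{teo}\label{stokes}
Stokes' formula holds on every complex space $X$. In particular $d_{\max}=d_{\min}$ in all degrees if $(X,h)$ is a compact Hermitian complex space.
\end{teo}

\begin{proof}
We use induction on $n=\dim X$, the case $n=0$ being trivial. By Prop.~\ref{structure} and the induction hypothesis, Stokes' formula holds in a chart outside a finite set. It remains to treat one singular point, and after rescaling we are in the situation above. Let $u\in\cL_c^k(U)$ and $y\in\cL_c^{2n-1-k}(U)$. Exchanging them if necessary, we may assume $k\le n-1$. By Prop.~\ref{solve}, $u=v+dw$ with $v,w$ admissible. By \eqref{adm},
$$\fb(u,y)=\fb(v,y)\pm\fb(w,dy)=0.\qedhere$$
\end{proof}

Lemma~\ref{ball} now applies on all of $U$. Take $\varphi=\mu\psi$ in \eqref{K2} and use the cutoffs $\chi(\psi/j)$. For every $L^2$ $k$-form on $(U,g)$ and every $\mu\in\R$ we obtain
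\begin{equation}\label{DF}
Q_{\mu\psi}(u)\ge2\mu(k-n)\|u\|^2 .
\end{equation}
Since $Q_{\mu\psi}(u)\le2Q_0(u)+4\mu^2\|u\|^2$, the choice $\mu=\pm1/4$ gives the Donnelly-Fefferman estimate
\begin{equation}\label{gap}
\|u\|^2\le8\,Q_0(u)\qquad(k\ne n).
\end{equation}

Let $IC_X$ be the middle perversity intersection complex, normalized to be the constant sheaf $\C$ in degree $0$ on $\reg(X)$. We use the following facts from \cite{GM} and \cite[Ch.~V]{Bo}. The complex $IC_X$ is a topological invariant, and $IC_{\C\times Y}\simeq\pr^{-1}IC_Y$. Given its restriction to $\reg(X)$, it is characterized by local conditions. If $j$ is the inclusion of the complement of a point, then $IC_X\simeq\tau_{\le n-1}Rj_*j^{-1}IC_X$. Finally $IH^\bullet$ and $IH^\bullet_c$ are finite dimensional for the bounded subanalytic complex spaces considered below.

\begin{teo}\label{IC}
On every complex space $X$ the complex $\cL^\bullet$ is quasi-isomorphic to $IC_X$. Hence $\cL^\bullet(X)$ and $\cL_c^\bullet(X)$ compute $IH^\bullet(X,\C)$ and $IH_c^\bullet(X,\C)$, and the second point of Th.~\ref{A} holds.
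\end{teo}

\begin{proof}
On $\reg(X)$ the complex $\cL^\bullet$ resolves $\C$. By induction on $n$, Prop.~\ref{structure} and \eqref{homotopy}, the statement holds outside a discrete set. So assume that $0\in\sing(U)$, that the statement holds on $U^*$, and that $\Psi:(0,\infty)\times L\to U^*$ is as in Prop.~\ref{structure}. Let $H^k(L)$ be the cohomology of $d_{\max}$ on $L^\circ$. By \eqref{homotopy}, $\pr^*$ identifies it with the cohomology of $\cL^\bullet$ on each punctured neighbourhood $\Psi((s,\infty)\times L)$. In particular $H^k(L)\cong IH^k(U^*)$ is finite dimensional, so $d_{\max}$ has closed range on $L^\circ$. By the bounds on $\Psi$, the pull-back of an $L^2$ form on $L^\circ$ has polynomial growth, and $K$ preserves polynomial growth.

Let $\mathcal H^k$ be the cohomology of the stalk $\cL_0^\bullet$, and let $\rho_k:\mathcal H^k\to H^k(L)$ be the restriction map. We must show that $\rho_k$ is bijective for $k\le n-1$ and that $\mathcal H^k=0$ for $k\ge n$. Below, $\chi$ is a cutoff depending on $s$, equal to $1$ near the point $0$ and with sufficiently small support.

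\emph{$\rho_k$ is injective for $k\le n$.} This is clear for $k=0$. If $\rho_k[y]=0$, then $Ay=da$ on $L^\circ$. So $y=du$ near $0$, where $u=Ky+\pr^*a$ has polynomial growth. Prop.~\ref{solve}, applied to $\chi u$, gives $v\in\cL^{k-1}(U)$ with $dv=y$ near $0$.

\emph{$\rho_k$ is surjective for $k\le n-1$.} Let $a$ be a closed $L^2$ $k$-form on $L^\circ$, and apply Prop.~\ref{solve} to $\chi\pr^*a$. The resulting $v$ is closed near $0$. Averaging over an interval where $\chi=1$, we see that $a-Av$ is a weak limit of exact forms on $L^\circ$. It is therefore exact, and $\rho_k[v]=[a]$.

\emph{$\mathcal H^n=0$.} Let $\rho_n[y]=[b]$. Given a closed $L^2$ $(n-1)$-form $a$ on $L^\circ$, choose $v$ with $\rho_{n-1}[v]=[a]$. By Th.~\ref{stokes} the integral of $d\chi\wedge v\wedge y$ depends only on the classes of $v$ and $y$ on a punctured neighbourhood, and
$$\pm\int_{L^\circ}a\wedge b=\int d\chi\wedge v\wedge y=\fb(\chi v,y)=0.$$
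Hence $b$ is orthogonal to $\ker d^t_{\min}$ on $L^\circ$, and so it is exact. Thus $\rho_n$ is both zero and injective.

\emph{$\mathcal H^k=0$ for $k>n$.} After shrinking and rescaling the ball, a closed germ $y$ is square integrable on $U$ for the Euclidean metric. Then $\|y\|_{\mu\psi}<\infty$ for the metric $g$ if $\mu$ is large. By \eqref{DF} and (H), $y$ has a primitive in $\cL^{k-1}(U)$.
\end{proof}

Our next aim is a Poincar\'e lemma that is uniform over all points and scales. In the next two statements norms are Euclidean. \emph{Imposing $l$ conditions} means passing to a linear subspace of codimension at most $l$. Primitives are chosen with least norm, so that they depend linearly on the data.

Let $Y$ be analytic in an open set $\Omega\subset\C^N$, and let $0<\theta<1$. We say that $(Y,\Omega)$ has property $\mathrm P(\theta,C_0)$ if the following holds for every ball $B(x,r)\subset\Omega$: after imposing $C_0$ conditions, every closed $L^2$ form $v$ on $Y\cap B(x,r)$ has a primitive on $Y\cap B(x,\theta r)$ of norm at most $C_0r\|v\|$. We write $Z_r$ for the open $r$-neighbourhood of a set $Z\subset\C^N$.

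\begin{lem}\label{glue}
Assume $\mathrm P(\theta,C_0)$. Let $Z_r\subset\Omega$, $\operatorname{diam}Z\le R$ and $r\le R$. After imposing $C(R/r)^{2N}$ conditions, every closed $L^2$ $k$-form $v$ on $Y\cap Z_r$ has a primitive on $Y\cap Z_{r/2}$ of norm at most $Cr\|v\|$. Here $C$ depends only on $\theta$, $C_0$ and $N$.
\end{lem}

\begin{proof}
We omit the intersections with $Y$ and use induction on $k$. Put $s=\theta r/16$ and take a maximal $s$-separated set $\{x_i\}$ in $Z_{r/2}$. It has at most $C(R/r)^{2N}$ points. Impose the conditions given by $\mathrm P(\theta,C_0)$ on all the balls $B(x_i,r/2)$, which have bounded overlap. Then $v$ has a primitive on each $B(x_i,8s)$. For $k=0$ we are done.

Divide the points into a bounded number of families, in each of which the balls $B(x_i,8s)$ are disjoint. Let $G^j$ be the union of the balls $B(x_i,s)$ of the $j$-th family. The sets $G^j$ cover $Z_{r/2}$, and $v$ has a primitive of norm at most $Cr\|v\|$ on each $G^j_s$. We construct such a primitive on the $3^{-j}s$-neighbourhood of $G=G^1\cup\dots\cup G^j$, successively for $j=1,2,\dots$

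Put $G'=G^{j+1}$ and $\tau=3^{-j-1}s$. Let $w,w'$ be the primitives on $G_{3\tau}$ and $G'_{3\tau}$. The $(k-1)$-form $w-w'$ is closed on the $\tau$-neighbourhood of $G_\tau\cap G'_{2\tau}$. After $C(R/r)^{2N}$ further conditions we have $w-w'=dz$ on $G_\tau\cap G'_{2\tau}$, with $\|z\|\le C\tau r\|v\|$. Let $\chi$ be a cutoff supported in $G'_{2\tau}$, equal to $1$ on $G'_\tau$, with $|d\chi|\le C/\tau$. The forms $w-d(\chi z)$ on $G_\tau$ and $w'$ on $G'_\tau$ agree on the overlap and give the next primitive.
\end{proof}

\begin{prop}\label{poincare}
For every tame collection there is $C_0$ such that $(Y,\B)$ has property $\mathrm P(1/4,C_0)$ for every member $Y$.
\end{prop}

\begin{proof}
We use induction on $n$. For $n=0$ the members are finite sets of bounded cardinality. Let $n\ge1$. Passing to the collection of rescalings, we need only treat the ball $\B$ itself. All constants below are independent of $Y$.

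Let $S$ be as in Prop.~\ref{structure}. Since $\#S\le C$, there are a uniform $\eta\in(0,1/20)$ and a radius $s\in[1/2,3/4]$ such that the sphere $Z=\{|x|=s\}$ has distance at least $4\eta$ from $S$. We claim that $(Y\cap Z_{2\eta},Z_{2\eta})$ has property $\mathrm P(\theta,C)$ for uniform $\theta$ and $C$. As we may decrease $\theta$, it is enough to consider balls $B(x,3r)$ with $x\in Y$ and $r$ below a uniform bound. Let $v$ be closed on such a ball, and pull it back to $(-r,r)^2\times Y'$ by Prop.~\ref{structure}. Applying \eqref{homotopy} twice, we write it as $dw+\pr^*a$, where $a$ is closed on $Y'$, $\|w\|\le Cr\|v\|$ and $\|\pr^*a\|\le C\|v\|$. The rescaled sets $Y'$ form a tame collection of dimension $n-1$. So, after $C$ conditions, $a$ has a primitive of norm at most $Cr\|a\|$ on $Y'\cap B(x,r/4)$. Then $v$ has a primitive of norm at most $Cr\|v\|$ on $Y\cap B(x,r/8)$, which proves the claim.

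Now let $v$ be a closed $L^2$ $k$-form on $Y$. By Lemma~\ref{glue}, after $C$ conditions, $v=dw$ on $Y\cap Z_\eta$ with $\|w\|\le C\|v\|$. Let $\chi$ be a cutoff supported in $Z_\eta$ and equal to $1$ near $Z$, with $|d\chi|\le C$. Put $v'=v-d(\chi w)$ for $|x|<s$ and $v'=0$ elsewhere. Then $v'\in\cL^k_c(Y)$ is closed, $\|v'\|\le C\|v\|$, and $v'=v$ on $B(0,1/4)$.

By Th.~\ref{IC} and (F1), the cohomology of $\cL^\bullet_c(Y)$ has uniformly bounded dimension. So after $C$ further conditions $v'\in d\cL_c^{k-1}(Y)$. Let $w'$ be its primitive of least norm for the metric $g$. At least one of $k-1$ and $k$ differs from $n$, and in either case \eqref{gap} and (H) give $\|w'\|_g^2\le8\|v'\|^2_g$. Since $g$ is comparable with the Euclidean metric on $B(0,3/4)$, the proof is complete.
\end{proof}

Let $T$ be an operator on $L^2$ forms on a Hermitian complex space. We will need the following counting condition.
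\begin{itemize}
\item[(N)] In every chart there are $C$ and $R_0>0$ with this property. Let $|x|\le1/2$, $R\le R_0$ and $\nu\ge1/R$. If a subspace of $\cD(T)$ consists of forms supported in $B(x,R)$ and satisfying $\|Tu\|\le\nu\|u\|$, then its dimension is at most $C(R\nu)^{2N}$.
\end{itemize}

\begin{cor}\label{count}
On every Hermitian complex space, $T=(d,d^t)$ with domain $\cW(\reg(X),h)$ satisfies {\rm(N)}.
\end{cor}

\begin{proof}
Put $Z=B(x,R)$ and $r=\varepsilon/\nu$, with $0<\varepsilon<1$. Let $u$ belong to a subspace as in (N). We apply Lemma~\ref{glue} twice, as Prop.~\ref{poincare} permits. After $C(R/r)^{2N}$ conditions we have $du=dv$ on $Z_{r/2}$ and $u-v=dw$ on $Z_{r/4}$, with
$$\|v\|\le Cr\|du\|\le C\varepsilon\|u\|,\qquad\|w\|\le Cr\|u\|.$$
By Th.~\ref{stokes}, $\|u\|^2=\langle u,v\rangle+\langle d^tu,w\rangle\le C\varepsilon\|u\|^2$. For a small fixed $\varepsilon$ the conditions thus force $u=0$.
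\end{proof}

The sharp remainder comes from the fact that the geometry of $X$ degenerates only in real codimension two.

\begin{lem}\label{scale}
Each point of a Hermitian complex space has a neighbourhood $Z$ of finite volume in a chart, and a bounded measurable function $\delta>0$ defined almost everywhere on $Z$, such that:
\begin{enumerate}
\item Almost every $x\in Z$ is the centre of a holomorphic coordinate unit ball in $\reg(X)$, on which the coefficients of $\delta(x)^{-2}h$ and of its inverse are bounded in each $C^l$ norm, independently of $x$.
\item For $0<r\le1$ the set $\{\delta\le r\}$ has volume at most $Cr^2$ and is covered by $Cr^{2-2n}$ balls of radius $r$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose generic linear coordinates centred at the point. For small $\varepsilon$, each coordinate projection $\pi_I:\C^N\to\C^n$ makes a small neighbourhood $U_I$ of the point a finite branched covering of $B(0,4\varepsilon)$. Let $Z$ be the part of $X$ in a closed ball, so small that $Z\subset U_I$ and $\pi_I(Z)\subset B(0,\varepsilon)$ for all $I$. On $\reg(X)$ consider the ratios $J_{I'I}=dz_{I'}/dz_I$ of the coordinate $n$-forms. Let $\Sigma_I$ be the closure of the part in $B(0,3\varepsilon)$ of the image under $\pi_I$ of the following points of $U_I$: singular points, critical points of $\pi_I$, and points where some $J_{I'I}$ equals $0$ or $1$ without being locally constant. This is a compact subanalytic set of dimension at most $2n-2$. Hence it is covered by $Cr^{2-2n}$ balls of radius $r$ \cite[Ch.~5]{YC}.

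Divide $Z\cap\reg(X)$ into subanalytic sets $Z^I$ on which $|J_{I'I}|\le1$ for all $I'$. For $x\in Z^I$ put
$$\delta(x)=\tfrac14\min\big(\varepsilon,\dist(\pi_I(x),\Sigma_I)\big).$$
If $\delta=\delta(x)>0$, then $\pi_I$ has a holomorphic inverse branch $\gamma$ through $x$ on $B(\pi_I(x),4\delta)$. Each $J_{I'I}\circ\gamma$ is constant or omits $0$ and $1$, and has modulus at most $1$ at the centre. By Schottky's theorem, applied on complex lines, it is bounded by an absolute constant on the ball of radius $2\delta$. The first derivatives of the components of $\gamma$ are $0$ or, up to sign, among these functions. Cauchy's estimates give the first property.

By cell decomposition, $Z^I$ is a finite union of graphs of continuous maps over subanalytic cells of $\C^n$. By \cite{Ku} we may subdivide so that any two points $a,b$ of a cell are joined within it by an arc of length at most $C|a-b|$. Each of the maps is locally the restriction of an inverse branch of $\pi_I$, whose derivative is bounded at points of $Z^I$. So these maps are Lipschitz. Thus $Z$ has finite volume, and the second property follows from the covering estimate for $\Sigma_I$.
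\end{proof}

We recall the local Weyl law; see \cite{Ho1} and \cite[Sections 17.4, 17.5]{Ho2}. Let $P$ be a nonnegative self-adjoint extension of an operator with principal symbol $|\xi|^2\operatorname{Id}$, acting on a Hermitian bundle of rank $\varrho$ over a Riemannian manifold of dimension $2n$. Let $e(x,\mu)$ be the pointwise trace of the kernel of its spectral projection $E_\mu$ for $[0,\mu^2]$. Suppose that $x$ is the centre of a coordinate unit ball on which the metrics, their inverses and the coefficients of $P$ satisfy given $C^l$ bounds for all $l$. Then
\begin{equation}\label{localweyl}
|e(x,\mu)-\varrho\,c_n\mu^{2n}|\le C\mu^{2n-1}\quad(\mu\ge1),\qquad c_n=\frac1{(4\pi)^nn!}.
\end{equation}
The constant depends only on $n$, $\varrho$ and the given bounds. Indeed the proof uses only the Fourier Tauberian theorem for the monotone function $e(x,\cdot)$, and the kernel of $\cos(s\sqrt P)$ near $(x,x)$ for small $s$, which is given by Hadamard's parametrix in the coordinate ball.

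\begin{prop}\label{abstract}
Let $(X,h)$ be compact. Let $T$ be a closed extension, between the minimal and maximal ones, of $(d,d^t)$ on $k$-forms or of $\sqrt2(\db,\db^t)$ on $(p,q)$-forms. Assume that $\cD(T)$ is stable under multiplication by Lipschitz functions and that {\rm(N)} holds. Then $P=T^*T$ has discrete spectrum and, with $\varrho$ the rank of the bundle of forms,
$$N(P,\lambda)=\varrho\,c_n\vol_h(\reg(X))\,\lambda^n+O(\lambda^{n-\frac12}).$$
\end{prop}

\begin{proof}
We first prove that, in a chart, for $|x_0|\le1/2$ and all large $\mu$,
\begin{equation}\label{localtrace}
\int_{X\cap B(x_0,1/\mu)}e(x,\mu)\le C .
\end{equation}
The operator $\mathcal T=\left(\begin{smallmatrix}0&T^*\\T&0\end{smallmatrix}\right)$ is self-adjoint. For a real Lipschitz function $\chi$, the operator $e^{-\chi}\mathcal Te^{\chi}-\mathcal T$ has norm at most $C\|d\chi\|_\infty$. Hence $\|e^{-\chi}e^{is\mathcal T}e^{\chi}\|\le\exp(C|s|\|d\chi\|_\infty)$. Taking $\chi=\tau(R-|x-x_0|)_+$ and $\tau\to\infty$, we see that $\cos(s\sqrt P)$ enlarges the radius of a ball containing the support by at most $C|s|$. Put
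$$F=\int_0^1\cos(s\sqrt P/\mu)\,ds=\frac{\sin(\sqrt P/\mu)}{\sqrt P/\mu},\qquad B_j=B\big(x_0,(1+Cj)/\mu\big),\qquad F_j=F\,1_{B_j}$$
for $0\le j<2N$. Then $F_ju$ is supported in $B_{j+1}$ and $\|TF_ju\|\le\mu\|u\|$. Suppose that $\|F_ju\|\ge\varepsilon\|u\|$ on a subspace, where $0<\varepsilon\le1$. By (N), applied to its image with $\nu=\mu/\varepsilon$, this subspace has dimension at most $C\varepsilon^{-2N}$. So $F_j$ is compact and its $l$-th singular value is at most $Cl^{-1/(2N)}$. In particular its Schatten norm of exponent $4N$ is bounded. By H\"older's inequality $F^{2N}1_{B_0}=F_{2N-1}\cdots F_0$ has bounded Hilbert-Schmidt norm. Since $F\ge\sin1$ on the range of $E_\mu$, the same is true of $E_\mu1_{B_0}$. This is \eqref{localtrace}.

As $X$ is compact, \eqref{localtrace} shows that $E_\mu$ has finite rank, so the spectrum is discrete. Divide $X$ into finitely many measurable sets $X'$, each contained in a small neighbourhood as in Lemma~\ref{scale}. By that lemma and \eqref{localtrace},
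$$\int_{X'\cap\{\delta\le1/\mu\}}\big(e(x,\mu)+\varrho\,c_n\mu^{2n}\big)\le C\mu^{2n-2}.$$
Where $\delta>1/\mu$, we apply \eqref{localweyl} to the metric $\delta(x)^{-2}h$ and obtain
$$|e(x,\mu)-\varrho\,c_n\mu^{2n}|\le C\mu^{2n-1}/\delta(x).$$
The function $1/\delta$ is integrable, because $\vol\{\delta\le r\}\le Cr^2$. Integrating over $X$ and putting $\lambda=\mu^2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Th.~\ref{B}]
By Th.~\ref{stokes}, $\Delta_k=T^*T$, where $T=(d,d^t)$ acts on the $k$-forms in $\cW(\reg(X),h)$. The Friedrichs extension is $T_{\min}^*T_{\min}$. Both $T$ and $T_{\min}$ satisfy (N) by Cor.~\ref{count}, so Prop.~\ref{abstract} gives discreteness and \eqref{weyl}. Formula \eqref{heat} follows from $\Tr(e^{-tP})=t\int_0^\infty e^{-t\lambda}N(P,\lambda)\,d\lambda$.
\end{proof}

We end this section with a consequence for Hodge theory.

\begin{cor}
In the setting of Th.~\ref{A}, the inclusion $\cW(\reg(X),h)\hookrightarrow L^2\Omega^\bullet(\reg(X),h)$ is compact, and $\ker\Delta_k\cong IH^k(X,\C)$. If $X$ is a subvariety of a compact K\"ahler manifold, with the induced metric, then $\ker\Delta_k$ is the direct sum of its subspaces of pure bidegree.
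\end{cor}

\begin{proof}
The first statement follows from Th.~\ref{A} and Th.~\ref{B}. In the K\"ahler case $\reg(X)$ admits a complete K\"ahler metric \cite[Section 1]{De}, so Prop.~\ref{kahler} applies.
\end{proof}

\section{The Hodge-Kodaira Laplacian in arbitrary dimension}

In this section we prove Th.~\ref{Cc}. The Friedrichs extension of $\Delta_{\db,p,q}=\db\,\db^t+\db^t\db$ equals $\frac12T^*T$, where $T$ is the minimal extension of $\sqrt2(\db,\db^t)$. The absolute extension is obtained in the same way from the domain $\cD(\db_{\max})\cap\cD(\db^t_{\min})$, and the relative extension from $\cD(\db_{\min})\cap\cD(\db^t_{\max})$. Since $h$ need not be K\"ahler, we compare these operators with the de Rham complex through a decomposition which involves no adjoint of $\db$.

\begin{lem}\label{decomp}
Let $(U,g)$ be as in Section~2, and let $s>0$. Let $u$ be a $(p,q)$-form in $\cD(\db_{\min})$, or an $(n,q)$-form in $\cD(\db_{\max})$. Then $u=z+\db a+b$, where $z\in\cW(\reg(U),g)$ depends linearly on $u$ and
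$$\|z\|\le\|u\|,\qquad\|Dz\|\le s^{-1}\|u\|,\qquad\|a\|\le s\|u\|,\qquad\|b\|\le s\|\db u\|.$$
\end{lem}

\begin{proof}
In the first case it is enough, by continuity, to treat $u\in\Omega_c^{p,q}(\reg(U))$. Let $g_j=g+\hat g/j$ be complete K\"ahler metrics as in Prop.~\ref{kahler}. In the first case the $g_j$-norms of $u$ and $\db u$ converge to their $g$-norms. In the second case they are bounded by the $g$-norms, because the $L^2$-norm of an $(n,q)$-form does not increase when the metric increases \cite{De}. For $g_j$ we have $\Delta_j=2(\db\,\db_j^*+\db_j^*\db)$, and $R_j=(1+s^2\Delta_j)^{-1}$ commutes with $\db$. Hence
$$u=R_ju+\db\big(2s^2\db_j^*R_ju\big)+2s^2\db_j^*R_j\db u .$$
By the spectral theorem $\|R_j\|\le1$, $\|D_jR_j\|\le s^{-1}$ and $\|2s^2\db_j^*R_j\|\le s$. We take weak limits along a fixed free ultrafilter, which preserves linearity.
\end{proof}

\begin{proof}[Proof of Th.~\ref{Cc}]
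The conjugate linear Hodge star operator intertwines the relative extension in bidegree $(0,q)$ with the absolute extension in bidegree $(n,n-q)$. So we consider only the Friedrichs extension, and the absolute extension with $p=n$. By Prop.~\ref{abstract} it suffices to verify (N) for the corresponding $T$; the factor $\frac12$ then accounts for the constant in \eqref{weyl2}.

Let $U$ be a chart, and let $u$ belong to a subspace as in (N). The metrics $g$ and $h$ are comparable on $B(0,3/4)$. Apply Lemma~\ref{decomp} with $s=\varepsilon/\nu$. Let $\chi$ be a cutoff supported in $B(x,2R)$, equal to $1$ near $\overline{B(x,R)}$, with $|d\chi|\le C/R$. Since $u\in\cD(\db^t_{\min})$ for $h$ and $\chi a\in\cD(\db_{\max})$, we have
$$\|u\|_h^2=\langle u,\chi z\rangle_h+\langle\db^tu,\chi a\rangle_h+\langle u,\chi b\rangle_h\le\|u\|_h\|\chi z\|_h+C\varepsilon\|u\|^2_h .$$
For a small fixed $\varepsilon$ this gives $\|\chi z\|_h\ge\frac12\|u\|_h$. Thus $u\mapsto\chi z$ is injective, and for the metric $g$
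$$\|D(\chi z)\|\le C(s^{-1}+R^{-1})\|u\|\le C\nu\|\chi z\|.$$
By Cor.~\ref{count}, applied to $(U,g)$, the dimension of the subspace is at most $C(R\nu)^{2N}$.
\end{proof}

In particular the Hodge-Dolbeault operator $\db_{\max}+\db^t_{\min}$ on $L^2\Omega^{n,\bullet}(\reg(X),h)$ has discrete spectrum, since its square is the direct sum of the absolute extensions of $\Delta_{\db,n,q}$. This was proved in \cite{Bei} for $n=2$ and in \cite{Bei2} for isolated singularities.

\begin{thebibliography}{99}

\bibitem{Bei} F. Bei, On the Laplace-Beltrami operator on compact complex spaces, \emph{Trans. Amer. Math. Soc.} 372 (2019), 8477--8505; arXiv:1706.05962.

\bibitem{Bei2} F. Bei, Degenerating Hermitian metrics and spectral geometry of the canonical bundle, \emph{Adv. Math.} 328 (2018), 750--800.

\bibitem{Bo} A. Borel et al., \emph{Intersection cohomology}, Progr. Math. 50, Birkh\"auser, 1984.

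\bibitem{BL1} J. Br\"uning, M. Lesch, K\"ahler-Hodge theory for conformal complex cones, \emph{Geom. Funct. Anal.} 3 (1993), 439--473.

\bibitem{BL2} J. Br\"uning, M. Lesch, On the spectral geometry of algebraic curves, \emph{J. Reine Angew. Math.} 474 (1996), 25--66.

\bibitem{Ch} J. Cheeger, On the Hodge theory of Riemannian pseudomanifolds, \emph{Proc. Sympos. Pure Math.} 36 (1980), 91--146.

\bibitem{CGM} J. Cheeger, M. Goresky, R. MacPherson, $L^2$-cohomology and intersection homology of singular algebraic varieties, \emph{Ann. of Math. Stud.} 102 (1982), 303--340.

\bibitem{CPR} Y. Chitour, D. Prandi, L. Rizzi, Weyl's law for singular Riemannian manifolds, arXiv:1903.05639.

\bibitem{De} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, \emph{Ann. Sci. \'Ecole Norm. Sup.} 15 (1982), 457--511.

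\bibitem{DF} H. Donnelly, C. Fefferman, $L^2$-cohomology and index theorem for the Bergman metric, \emph{Ann. of Math.} 118 (1983), 593--618.

\bibitem{DM} L. van den Dries, C. Miller, Geometric categories and o-minimal structures, \emph{Duke Math. J.} 84 (1996), 497--540.

\bibitem{GKS} V. Gol'dshtein, V. Kuz'minov, I. Shvedov, Differential forms on Lipschitz manifolds, \emph{Siberian Math. J.} 23 (1982), 151--161.

\bibitem{GM} M. Goresky, R. MacPherson, Intersection homology II, \emph{Invent. Math.} 72 (1983), 77--129.

\bibitem{Gr} H. Grauert, Charakterisierung der Holomorphiegebiete durch die vollst\"andige K\"ahlersche Metrik, \emph{Math. Ann.} 131 (1956), 38--75.

\bibitem{GL} D. Grieser, M. Lesch, On the $L^2$-Stokes theorem and Hodge theory for singular algebraic varieties, \emph{Math. Nachr.} 246/247 (2002), 68--82.

\bibitem{HY} I. Halupczok, Y. Yin, Lipschitz stratifications in power-bounded o-minimal fields, \emph{J. Eur. Math. Soc.} 20 (2018), 2717--2767.

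\bibitem{Ho1} L. H\"ormander, The spectral function of an elliptic operator, \emph{Acta Math.} 121 (1968), 193--218.

\bibitem{Ho2} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{Iv} V. Ivrii, \emph{Microlocal analysis and precise spectral asymptotics}, Springer, 1998.

\bibitem{Kok} G. Kokarev, Bounds for Laplace eigenvalues of K\"ahler metrics, \emph{Adv. Math.} 365 (2020), 107061.

\bibitem{Ku} K. Kurdyka, On a subanalytic stratification satisfying a Whitney property with exponent 1, \emph{Lecture Notes in Math.} 1524 (1992), 316--322.

\bibitem{LT} P. Li, G. Tian, On the heat kernel of the Bergmann metric on algebraic varieties, \emph{J. Amer. Math. Soc.} 8 (1995), 857--877.

\bibitem{Mo} T. Mostowski, Lipschitz equisingularity, \emph{Dissertationes Math.} 243 (1985).

\bibitem{Oh1} T. Ohsawa, Cheeger-Goreski-MacPherson's conjecture for the varieties with isolated singularities, \emph{Math. Z.} 206 (1991), 219--224.

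\bibitem{Oh2} T. Ohsawa, On the $L^2$ cohomology of complex spaces, \emph{Math. Z.} 209 (1992), 519--530; II, \emph{Nagoya Math. J.} 127 (1992), 49--59.

\bibitem{OR} N. {\O}vrelid, J. Ruppenthal, $L^2$-properties of the $\db$ and the $\db$-Neumann operator on spaces with isolated singularities, arXiv:1212.1777.

\bibitem{PS} W. Pardon, M. Stern, Pure Hodge structure on the $L_2$-cohomology of varieties with isolated singularities, \emph{J. Reine Angew. Math.} 533 (2001), 55--80.

\bibitem{Pa} A. Parusi\'nski, Lipschitz properties of semi-analytic sets, \emph{Ann. Inst. Fourier} 38 (1988), no. 4, 189--213.

\bibitem{Ru} J. Ruppenthal, The Dolbeault complex with weights according to normal crossings, arXiv:0803.1187.

\bibitem{Sa} J. E. Sampaio, Bi-Lipschitz homeomorphic subanalytic sets have bi-Lipschitz homeomorphic tangent cones, \emph{Selecta Math.} 22 (2016), 553--559.

\bibitem{Se} R. Seeley, A sharp asymptotic remainder estimate for the eigenvalues of the Laplacian in a domain of $\R^3$, \emph{Adv. Math.} 29 (1978), 244--269.

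\bibitem{Si} C. Simpson, Higgs bundles and local systems, \emph{Publ. Math. IH\'ES} 75 (1992), 5--95.

\bibitem{Wi} E. Witten, Supersymmetry and Morse theory, \emph{J. Differential Geom.} 17 (1982), 661--692.

\bibitem{YC} Y. Yomdin, G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
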